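\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\TTmax{\mathbb{T}_{\max}}
\newcommand\One{\boldsymbol{1}}
\newcommand\Bases{\mathcal{B}}
\newcommand\Cells{\mathcal{P}}
\newcommand\eps{\varepsilon}
\newcommand\Def[1]{\textbf{#1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tconv}{tconv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rk}{rk}

\title{The Sharp First Selection Lemma and Matroid Simplicial Depth}
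\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    B\'ar\'any (1982) showed that a positive fraction of the simplices spanned
    by a finite set in $\RR^d$ have a point in common, and Gromov (2010)
    extended this to continuous images of simplices. We determine the optimal
    fraction in every dimension. In both settings it is $(d+1)!/(d+1)^{d+1}$,
    which matches the upper bound of Bukh--Matou\v{s}ek--Nivasch (2010). Our
    proof replaces coboundary expansion by convex partitions of a cube and a
    sharp slicing inequality.

    We also treat the matroid simplicial depth of Loho and Sanyal. For every
    matroid of rank $d+1$ and every continuous map of its independence complex
    to $\RR^d$, some point is covered by a $37^{-(d+1)}$ fraction of the bases.
    This is optimal up to the base of the exponential. Both results apply to
    tropical convex hulls.
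\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

One of the first applications of the Colorful Carath\'eodory Theorem was the
following statement, now known as the first selection lemma.

\begin{theorem}[\cite{Barany}]\label{thm:Barany}
    For every $d \ge 1$ there is $c > 0$ such that for any $n \ge d+1$ points
    in $\RR^d$, some point is contained in at least $c\binom{n}{d+1}$ of the
    closed $d$-simplices that they span.
\end{theorem}

Let $c_d$ be the supremum of the constants that work for all large $n$. Boros
and F\"uredi~\cite{BorosFuredi} proved $c_2 \ge \frac29$. B\'ar\'any's bound
$c_d \ge (d+1)^{-d}$ was improved by Wagner~\cite{Wagner} and, for $d=3$, by
Basit et al.~\cite{BMRR}. In the other direction, Bukh, Matou\v{s}ek, and
Nivasch~\cite{BMN} constructed point sets showing that
\begin{equation}\label{eq:upper}
    c_d \ \le \ \frac{(d+1)!}{(d+1)^{d+1}} \, .
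\end{equation}
Equality has been conjectured (see~\cite{BMRR}) and was known for $d \le 2$.

Gromov~\cite{Gromov10} found that linearity plays no role in
Theorem~\ref{thm:Barany}. It remains true for every continuous map from the
$d$-skeleton of a simplex to $\RR^d$, and the corresponding constant satisfies
\[
    c_d \ \ge \ c_d^{\mathrm{top}} \ \ge \ \frac{2d}{(d+1)\,(d+1)!} \, .
\]
His method, coboundary expansion, was simplified by Karasev~\cite{Karasev} and
refined in~\cite{MatousekWagner, KMS}. For $d=3$ the refinements give a lower
bound of about $0.074$, against $\frac{3}{32} \approx 0.094$
in~\eqref{eq:upper}. For large $d$ these lower bounds are of order
$d^{-(1+o(1))d}$, whereas~\eqref{eq:upper} is $e^{-(1+o(1))d}$.

Loho and Sanyal~\cite[Sect.~4.3]{LohoSanyal} proposed to count only those
simplices that are bases of a matroid. Let $M$ be a matroid of rank $d+1$ on a
ground set $E$, with set of bases $\Bases$; see~\cite{Oxley} for background.
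For $\sigma \subseteq E$ put
\[
    \Delta_\sigma \ := \ \Big\{ y \in \RR^E_{\ge0} : \sum_e y_e = 1, \
    \supp(y) \subseteq \sigma \Big\} \, .
\]
The \Def{independence complex} of $M$ is $\|M\| := \bigcup_{B \in \Bases}
\Delta_B$. The \Def{depth} of a continuous map $f : \|M\| \to \RR^d$ is
\[
    \depth(M,f) \ := \ \max_{z \in \RR^d} \ \#\{ B \in \Bases : z \in
    f(\Delta_B) \} \, .
\]
If $f$ is the linear extension of a configuration $V : E \to \RR^d$, then
$f(\Delta_B) = \conv(V(B))$ and this is the \Def{matroid simplicial depth}. The
theorems of B\'ar\'any and Gromov concern the \Def{uniform matroid}
$U_{d+1,n}$, whose bases are all $(d+1)$-subsets of an $n$-set. In
Section~\ref{sec:sharp} we settle this case.

\begin{theorem}\label{thm:sharp}
    Let $f : \|U_{d+1,n}\| \to \RR^d$ be continuous and let $e_0,\dots,e_d$ be
    independent samples from a probability distribution on $E$. Then there is
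    $z \in \RR^d$ with
    \[
        \Pr\big[\, z \in f(\Delta_{\{e_0,\dots,e_d\}}) \,\big] \ \ge \
        \frac{(d+1)!}{(d+1)^{d+1}} \, .
    \]
    In particular,
    $\depth(U_{d+1,n},f) \ge \big(\frac{n}{d+1}\big)^{d+1} -
    \frac{n^d}{2(d-1)!}$.
\end{theorem}

Together with~\eqref{eq:upper}, this determines both constants.

\begin{corollary}
    For all $d \ge 1$ we have
    $c_d = c_d^{\mathrm{top}} = (d+1)!/(d+1)^{d+1}$.
\end{corollary}

For other matroids less was known. Karasev~\cite{Karasev} obtained the fraction
$1/(d+1)!$ for colorful simplices, that is, for partition matroids. Lubotzky,
Meshulam, and Mozes~\cite{LMM} proved coboundary expansion for matroids whose
automorphism group is transitive on bases. Loho and Sanyal ask for bounds that
hold for every matroid. Constant maps have depth $|\Bases|$, so for
unrestricted configurations the issue is the lower bound. In
Section~\ref{sec:matroids} we prove the following.

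\begin{theorem}\label{thm:matroid}
    Let $M$ be a matroid of rank $d+1$ and let $f : \|M\| \to \RR^d$ be
    continuous. Then $\depth(M,f) \ge 37^{-(d+1)} \, |\Bases|$.
\end{theorem}

By~\eqref{eq:upper}, the number $37$ cannot be replaced by anything smaller
than $e$. Tropical simplices are continuous images of ordinary ones, so both
theorems hold in tropical convexity. In Section~\ref{sub:tropical} we show that
generic tropical configurations are extremal for Theorem~\ref{thm:sharp}.

Our proofs use no expansion. They rest on the convex partitions from Gromov's
earlier work on the waist of the sphere~\cite{Gromov03}, as developed by
Memarian~\cite{Memarian} and Klartag~\cite{Klartag}. We regard a point of a box
in $\RR^E$ as a vector of weights on $E$. A Borsuk--Ulam argument cuts the box
into almost $d$-dimensional convex cells such that the lightest bases at their
barycenters have a common point under $f$. We then show that the cells
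belonging to any one basis have small total volume, so that many bases must
occur. Section~\ref{sec:partitions} provides the partitions, and
Section~\ref{sec:end} collects some questions.

\section{Convex partitions}\label{sec:partitions}

Throughout, $d \ge 1$, $r := d+1$, and $E$ is a set with $n \ge r$ elements.

\subsection{Flat cells}\label{sub:flat}

A \Def{convex body} $P \subset \RR^E$ is a compact convex set with non-empty
interior. We write $m(P)$ for its barycenter. We call $P$ \Def{$\eps$-flat} if
all its points are within Euclidean distance $\eps$ of a $d$-dimensional affine
subspace through $m(P)$. A \Def{partition} of a convex body $C$ is a finite
family of convex bodies, called \Def{cells}, with disjoint interiors and union
$C$.

The next result is a variant of Gromov's partition theorem~\cite{Gromov03};
see also~\cite{Memarian, Klartag}. We need it for a sequence of maps and
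include the proof.

\begin{proposition}\label{prop:partition}
    Let $C \subset \RR^E$ be a convex body, let $\eps > 0$, and let $F_1, F_2,
    \ldots : C \to \RR^d$ be uniformly bounded continuous maps. There are a
    partition $\Cells$ of $C$ into $\eps$-flat cells and a point $z \in \RR^d$
    with the following property. For every $P \in \Cells$ there are indices
    $j_1 < j_2 < \cdots$ and points $t^k \to m(P)$ with $F_{j_k}(t^k) \to z$.
\end{proposition}

\begin{proof}
    Let $L_0, L_1, \dots$ run cyclically through the $r$-dimensional
    coordinate subspaces of $\RR^E$. Fix $N$, let $A$ be the set of binary
    words of length less than $N$, and let $X := \prod_{a \in A} S(L_{|a|})$ be
    the product of the corresponding unit spheres. Every $v \in X$ defines
    convex bodies by $P_\varnothing := C$ and
    \[
        P_{a0} := \{ t \in P_a : \langle v_a, t - m(P_a) \rangle \le 0 \}
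        \, , \qquad
        P_{a1} := \{ t \in P_a : \langle v_a, t - m(P_a) \rangle \ge 0 \} \, .
    \]
    The bodies $P_b$ with $|b| = N$ form a partition $\Cells(v)$ of $C$. They
    depend continuously on $v$, and so do their barycenters.

    We first show that for large $N$ all cells are $\eps$-flat, whatever $v$
    is. By a classical result of Minkowski, the distance from $m(P_a)$ to
    either supporting hyperplane orthogonal to $v_a$ is at least
    $\frac{1}{n+1}$ times the distance between the two. Let $K$ be the
    orthogonal projection of $P_a$ to $L_{|a|}$. Since $v_a \in L_{|a|}$, the
    projections of $P_{a0}$ and $P_{a1}$ are the two pieces into which the cut
    divides $K$, and each contains a homothetic copy of $K$ with ratio
    $\frac1{n+1}$. Hence each has volume at most $(1-(n+1)^{-r})\vol_r(K)$.
    It follows that the volumes of all $r$-dimensional coordinate projections
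    of all cells tend to $0$ uniformly as $N \to \infty$. On the other hand,
    let $P$ be a body that is not $\eps$-flat. We can successively choose
    $p_1,\dots,p_r \in P$ such that $p_i$ has distance more than $\eps$ from
    the affine hull of $m(P),p_1,\dots,p_{i-1}$. These points span an
    $r$-simplex of volume at least $\eps^r/r!$. By the Cauchy--Binet formula,
    one of its coordinate projections has volume at least
    $\binom{n}{r}^{-1/2}\eps^r/r!$. This proves the claim, and we fix such an
    $N$.

    Next let $F : C \to \RR^d$ be continuous and define $\Phi : X \to
    (\RR^d)^A$ by
    \[
        \Phi(v)_a \ := \ \sum_{w} F(m(P_{a0w})) - \sum_{w} F(m(P_{a1w})) \, ,
    \]
    where $w$ runs over the words of length $N-|a|-1$. For $a \in A$ consider
    the signed permutation of coordinates that negates the coordinate $a$ and
    exchanges the coordinates $a0w$ and $a1w$ for all $w$. These involutions
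    generate the automorphism group $G$ of the binary tree of depth $N$, which
    has order $2^{|A|}$. The group acts on $X$ and on $(\RR^d)^A$, and $\Phi$
    is equivariant. The action on $X$ is free: an element $g \neq 1$ negates
    the coordinate of a shortest word whose two children it exchanges. Thus
    $\Phi$ is a section of a vector bundle of rank $d|A|$ over the closed
    manifold $X/G$ of the same dimension. Identify each $L_i$ with
    $\RR^{d+1}$. Forgetting the last coordinate of every $v_a$ gives another
    equivariant map. Its $2^{|A|}$ zeros are transversal and form a single
    orbit. So the mod~$2$ Euler number of the bundle is $1$, and $\Phi$ has a
    zero $v$. By induction from the leaves, $F$ takes the same value at the
    barycenters of all cells of $\Cells(v)$.

    Applying this to $F_j$ gives $v^j \in X$ and a common value $z^j$. Along a
    subsequence we have $v^j \to v$ and $z^j \to z$. Then $\Cells(v)$ and $z$
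    are as required.
\end{proof}

\subsection{Barycenters}\label{sub:barycenters}

Let $P$ be a convex body, let $t$ be uniformly distributed in $P$, and let
$\phi$ be an affine map onto a $k$-dimensional space. By the Brunn--Minkowski
inequality, the density $\rho$ of $U := \phi(t)$ is log-concave. Since $\EE\, U
= \phi(m(P))$, Jensen's inequality gives
\begin{equation}\label{eq:Jensen}
    \log \rho(\phi(m(P))) \ \ge \ \EE \log \rho(U) \, .
\end{equation}
We need two consequences. The first says that a fixed share of a flat cell lies
near its barycenter, independently of $n$.

\begin{lemma}\label{lem:shrink}
    Let $P$ be $\eps$-flat with barycenter $m$ and let $0 < \lambda < 1$. There
    is $P' \subseteq P$ with $\vol(P') \ge \lambda^d \vol(P)$ all of whose
    points are within distance $2\eps$ of $m + \lambda(P-m)$. In particular, if
    $P \subset \RR^E_{\ge0}$, then
    \[
        t_e \ \ge \ (1-\lambda)\, m_e - 2\eps \qquad \text{ for all } t \in P'
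        \text{ and } e \in E \, .
    \]
\end{lemma}

\begin{proof}
    Let $\phi$ be the orthogonal projection onto the affine subspace that
    witnesses flatness, and put $P' := \{ t \in P : \phi(t) \in m +
    \lambda(\phi(P) - m) \}$. The statement on distances follows because $\phi$
    moves every point of $P$ by at most $\eps$. By log-concavity,
    \[
        \frac{\vol(P')}{\vol(P)} \ = \ \lambda^d \int_{\phi(P)} \rho(m +
        \lambda(u-m))\, du \ \ge \ \lambda^d \; \EE \Big(
        \frac{\rho(m)}{\rho(U)} \Big)^{1-\lambda} .
    \]
    The last expectation is at least $1$ by~\eqref{eq:Jensen} and the convexity
    of the exponential function.
\end{proof}

For the second consequence let $\phi : \RR^E \to \RR^k$ be linear and
surjective with kernel $H$. We normalize the Lebesgue measure $\vol_H$ on $H$
so that $\vol$ is the product of $\vol_k$ and $\vol_H$. If $m(P) \in H$, then
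\begin{equation}\label{eq:density}
    \rho(0) \ = \ \vol_H(P \cap H) / \vol(P) \, .
\end{equation}
In this case $H$ meets the interior of $P$. Therefore the slices $P \cap H$ of
different such cells of a partition have disjoint relative interiors.

\begin{lemma}\label{lem:negligible}
    Let $\Cells'$ be a family of cells in a partition of $C$, all with
    barycenter in $H$. Then
    \[
        \sum_{P \in \Cells'} \vol(P) \ \le \ \vol_H(C \cap H) \cdot \max_{P \in
        \Cells'} \vol_k(\phi(P)) \, .
    \]
    If $k = d+1$ and the cells are $\eps$-flat, the right-hand side is
    $O(\eps)$, with a constant depending only on $C$ and $\phi$.
\end{lemma}

\begin{proof}
    We have $\EE \log (1/\rho(U)) \le \log \EE (1/\rho(U)) = \log
    \vol_k(\phi(P))$. With~\eqref{eq:Jensen} and~\eqref{eq:density} this gives
    Spingarn's inequality~\cite{Spingarn}
    \[
        \vol(P) \ \le \ \vol_H(P \cap H)\,\vol_k(\phi(P)) \, .
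    \]
    Now sum over $P$. If $P$ is $\eps$-flat, then $\phi(P)$ is a subset of
    $\phi(C)$ within distance $O(\eps)$ of a subspace of dimension at most $d$.
\end{proof}

\section{The sharp constant}\label{sec:sharp}

\subsection{A slicing inequality}\label{sub:slicing}

For $B \subseteq E$ with a fixed element $e_0 \in B$ put
\[
    \phi_B(t) \ := \ (t_e - t_{e_0})_{e \in B \setminus e_0} \, , \qquad
    H_B \ := \ \ker \phi_B \, .
\]
On $H_B$ the coordinates in $B$ have a common value $\theta(t)$, and
$\vol_{H_B}$ is the standard measure in the coordinates $\theta$ and $(t_e)_{e
\notin B}$. The constant in Theorem~\ref{thm:sharp} comes from the following
inequality.

\begin{lemma}\label{lem:slice}
    Let $|B| = r$ and let $P \subset \RR^E_{\ge0}$ be a convex body with $m(P)
    \in H_B$. Let $\theta^+$ be the maximum of $\theta$ on $P \cap H_B$. Then
    \[
        \vol(P) \ \le \ \frac{r^r}{d!}\,(\theta^+)^d \, \vol_{H_B}(P \cap H_B)
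        \, .
    \]
\end{lemma}

\begin{proof}
    Let $K \subset \RR^B_{\ge0}$ be the coordinate projection of $P$, and
    regard $\phi := \phi_B$ also as a map on $\RR^B$. The line $\RR\One$ passes
    through the interior of $K$ and leaves $K$ at $\theta^+\One$. A supporting
    hyperplane at this point therefore has the form
    \[
        \langle a, y \rangle \le \theta^+ \ \text{ for all } y \in K \, ,
        \qquad \text{ where } \langle a, \One \rangle = 1 \, .
    \]
    For $u \in \RR^d$ let $\ell(u) \in \RR^B$ be the unique point with
    $\phi(\ell(u)) = u$ and $\langle a, \ell(u) \rangle = \theta^+$. The map
    $\ell$ is affine with $\ell(0) = \theta^+\One$. For $y \in K$ we have
    $\ell(\phi(y)) = y + (\theta^+ - \langle a,y \rangle)\One \ge 0$. Hence on
    $\Omega := \phi(K)$ the vector $\ell(u)$ is non-negative and non-zero, and
    the affine function $q(u) := \langle \One, \ell(u) \rangle$ is positive.

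    Consider the map $(u,s) \mapsto s\,\ell(u)$ from $\Omega \times (0,\infty)$
    to $\RR^B_{\ge0}$. In the unimodular coordinates $(\phi(y), \langle a,y
    \rangle)$ on $\RR^B$ it reads $(u,s) \mapsto (su, s\theta^+)$. So it is
    injective with Jacobian $\theta^+ s^d$, and
    \begin{equation}\label{eq:polar}
        1 \ = \ \int_{\RR^B_{\ge0}} e^{-\langle \One, y \rangle}\, dy \ \ge \
        \int_\Omega \int_0^\infty e^{-s q(u)}\, \theta^+ s^d \, ds\, du \ = \
        \theta^+ d! \int_\Omega q(u)^{-r}\, du \, .
    \end{equation}
    Let $U$ and $\rho$ be as in Section~\ref{sub:barycenters}. Then $\EE\, q(U)
    = q(0) = r\theta^+$. We apply~\eqref{eq:Jensen}, then Jensen's inequality
    to each of two terms, and finally~\eqref{eq:polar}:
    \begin{align*}
        \log \rho(0) \ \ge \ \EE \log \rho(U)
        \ &= \ -r\, \EE \log q(U) - \EE \log \frac{q(U)^{-r}}{\rho(U)} \\
        &\ge \ -r \log (r\theta^+) - \log \int_\Omega q(u)^{-r}\,du
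        \ \ge \ \log \frac{d!}{r^r (\theta^+)^d} \, .
    \end{align*}
    The claim follows from~\eqref{eq:density}.
\end{proof}

\subsection{Counting simplices}\label{sub:counting}

We first prove an asymptotic version of Theorem~\ref{thm:sharp}. Put $\tau :=
n^{-1/2}$ and
\[
    \beta_n \ := \ 2d^2\tau + 2^d (1-\tau/4)^n \, .
\]
For fixed $d$ we have $\beta_n \to 0$ as $n \to \infty$.

\begin{proposition}\label{prop:asymptotic}
    For every continuous $f : \|U_{r,n}\| \to \RR^d$,
    \[
        \depth(U_{r,n},f) \ \ge \ (1-\beta_n)\, \frac{n(n-1)\cdots(n-d)}{r^r}
        \, .
    \]
\end{proposition}

\begin{proof}
    By compactness, a lower bound on the depth passes to uniform limits of
    maps. So we may assume that $f$ is linear on a fine subdivision and sends
    the vertices of the subdivision to generic points. Any $d+1$ generic affine
    subspaces of positive codimension in $\RR^d$ have empty intersection. Hence
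    for every $z$, a maximal family of pairwise disjoint sets $\sigma$ with
    $|\sigma| \le d$ and $z \in f(\Delta_\sigma)$ has at most $d$ members. Its
    union $S_z \subseteq E$ satisfies
    \begin{equation}\label{eq:generic}
        |S_z| \le d^2 \, , \qquad \sigma \cap S_z \neq \varnothing \
        \text{ whenever } |\sigma| \le d \text{ and } z \in f(\Delta_\sigma)
        \, .
    \end{equation}
    Extend $f$ continuously to the full simplex $\Delta_E$.

    Let $C := [0,1]^E$. For $t \in C$ let $\sigma(t)$ be the set of $e \in E$
    for which $t_e$ is minimal. Let $\psi_j(t) \in \Delta_E$ be the point whose
    $e$-th coordinate is proportional to $\max(0, \frac1j + \min_i t_i - t_e)$.
    If $t^k \to m$ and $j_k \to \infty$, then $\psi_{j_k}(t^k) \in
    \Delta_{\sigma(m)}$ for large $k$. Fix $\eta > 0$ and $0 < \eps \le
    \min(\eta/2, \tau/8)$. Proposition~\ref{prop:partition} for $F_j := f \circ
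    \psi_j$ yields a partition $\Cells$ of $C$ into $\eps$-flat cells and a
    point $z$ with
    \[
        z \ \in \ f(\Delta_{\sigma(m(P))}) \qquad \text{ for all } P \in \Cells
        \, .
    \]
    We call $\sigma(m(P))$ the \Def{label} of $P$ and bound the volume of the
    cells according to the size of their labels. Implied constants depend only
    on $n$.

    \emph{Labels with more than $r$ elements.} The barycenter of such a cell
    lies in $H_{B'}$ for some $B'$ with $|B'| = r+1$. By
    Lemma~\ref{lem:negligible}, these cells have total volume $O(\eps)$.

    \emph{Labels with fewer than $r$ elements.} First consider the cells whose
    barycenter has all coordinates larger than $\tau$. Lemma~\ref{lem:shrink}
    with $\lambda = \frac12$ shows that a $2^{-d}$ fraction of each lies in
    $[\tau/4,1]^E$. So their total volume is at most $2^d(1-\tau/4)^n$. Every
    other cell has $m(P)_e \le \tau$ for some $e \in S_z$,
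    by~\eqref{eq:generic}. For fixed $e$, the mean of $t_e$ over the union of
    such cells is at most $\tau$. A subset of $C$ of volume $v$ has mean at
    least $v/2$, so this union has volume at most $2\tau$. Altogether we get at
    most $\beta_n$.

    \emph{Labels with exactly $r$ elements.} Fix $B$ with $|B| = r$ and let $P$
    be a cell with label $B$ and barycenter $m \in H_B$. Call $P$ \Def{long} if
    there is $p \in P \cap H_B$ with $\|p-m\|_\infty > \eta$, and \Def{short}
    otherwise.

    Suppose that $P$ is long. Let $m + L$ be the affine subspace witnessing
    flatness and let $p'$ be the projection of $p$ onto it. Then $\|p'-m\| \ge
    \eta/2$ and $\phi_B(p'-m) = \phi_B(p'-p) = O(\eps)$. So $L$ contains a unit
    vector $w$ with $\phi_B(w) = O(\eps/\eta)$. Consequently $\phi_B(P)$ lies
    within distance $O(\eps/\eta)$ of $\phi_B(L \cap w^\perp)$, a proper
    subspace of $\RR^d$. By Lemma~\ref{lem:negligible}, the long cells have
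    total volume $O(\eps/\eta)$.

    Suppose that $P$ is short. Since $\theta(m)$ is the smallest coordinate of
    $m$, every $t \in P \cap H_B$ satisfies
    \[
        \theta^+ \le \theta(t) + 2\eta \qquad \text{ and } \qquad t_e \ge
        \theta(t) - 2\eta \ \text{ for all } e \notin B \, .
    \]
    By Lemma~\ref{lem:slice}, $\vol(P)$ is at most the integral of
    $\frac{r^r}{d!}(\theta(t)+2\eta)^d$ over $P \cap H_B$. These slices have
    disjoint relative interiors. Hence the short cells with label $B$ have
    total volume at most
    \[
        I(\eta) \ := \ \frac{r^r}{d!} \int_0^1 (\theta + 2\eta)^d \, (1 -
        \theta + 2\eta)^{n-r} \, d\theta \, .
    \]

    Every label $B$ with $r$ elements satisfies $z \in f(\Delta_B)$, so there
    are at most $\depth(U_{r,n},f)$ of them. Adding up all volumes gives
    \[
        1 \ \le \ \beta_n + O(\eps) + O(\eps/\eta) + \depth(U_{r,n},f) \cdot
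        I(\eta) \, .
    \]
    Let first $\eps \to 0$ and then $\eta \to 0$. The Beta integral $I(0) = r^r
    (n-r)!/n!$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
    Let $p$ be the distribution. Only finitely many families $\{\sigma : z \in
    f(\Delta_\sigma)\}$ occur as $z$ varies. So the largest probability is
    attained and depends continuously on $p$, and we may assume that $p$ is
    rational. For a large common denominator $N$, replace every $e \in E$ by
    $Np_e$ copies. Sending each copy to its original gives a simplicial map
    $\pi : \|U_{r,N}\| \to \|U_{r,n}\|$. By Proposition~\ref{prop:asymptotic}
    for $f \circ \pi$, some point is covered by at least a $(1-\beta_N)\,
    r!/r^r$ fraction of the $r$-sets of copies. Independent uniform samples of
    $r$ copies are distinct with probability $1 - O(1/N)$, and their originals
    are independent samples from $p$. Letting $N \to \infty$ proves the first
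    claim.

    If $p$ is uniform, the probability in question is at most
    $r!\,\depth(U_{r,n},f)/n^r + \binom r2/n$. This gives the second claim.
\end{proof}

\subsection{Tropical simplices}\label{sub:tropical}

Let $\TTmax := \RR \cup \{-\infty\}$ and $V : E \to \TTmax^d$. The
\Def{tropical convex hull} $\tconv(V(\sigma))$ consists of the coordinatewise
maxima $\max_{e \in \sigma}(\lambda_e \One + V(e))$ with $\lambda_e \in \TTmax$
and $\max_e \lambda_e = 0$. The map
\[
    f_V : \Delta_E \to \RR^d \, , \qquad f_V(y)_i \ := \ \frac{\max_e \, y_e
    \exp(V(e)_i)}{\max_e y_e}
\]
is continuous, and $f_V(\Delta_\sigma)$ is the coordinatewise exponential of
$\tconv(V(\sigma))$. Thus Theorems~\ref{thm:sharp} and~\ref{thm:matroid} have
the following consequence.

\begin{corollary}
    Let $M$ be a matroid of rank $d+1$ and $V : E \to \TTmax^d$. Some point
    lies in $\tconv(V(B))$ for at least $37^{-(d+1)}|\Bases|$ bases $B$. If $M
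    = U_{d+1,n}$, then this holds for at least $(\frac{n}{d+1})^{d+1} - O(n^d)$
    bases.
\end{corollary}

The second bound is attained by almost every configuration. This also gives a
short proof, independent of~\cite{BMN}, that Theorem~\ref{thm:sharp} is sharp
for continuous maps.

\begin{proposition}
    If the $dn$ coordinates of $V : E \to \RR^d$ are linearly independent over
    $\mathbb{Q}$, then $\depth(U_{r,n},f_V) \le (n/r)^r + d\binom{n-1}{d}$.
\end{proposition}

\begin{proof}
    Fix $z \in \RR^d$ and append a coordinate $0$ to $z$ and to all $V(e)$.
    Join $e \in E$ to $i \in \{1,\dots,r\}$ if $i$ maximizes $V(e)_i - z_i$. By
    the sector criterion~\cite[Prop.~9]{DevelinSturmfels}, we have $z \in
    \tconv(V(B))$ if and only if every $i$ has a neighbor in $B$. A cycle in
    this bipartite graph would give an integer relation among the coordinates
    of $V$. So the graph is a forest, and at most $d$ elements of $E$ have
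    degree larger than one. At most $d\binom{n-1}{d}$ sets $B$ contain such an
    element. Every other set $B$ covering $z$ takes one element from each of
    $r$ disjoint subsets of $E$, which leaves at most $(n/r)^r$ possibilities.
\end{proof}

\section{Arbitrary matroids}\label{sec:matroids}

Let $M$ be a matroid of rank $r$. Deleting loops changes nothing, so we assume
that there are none. For $t \in \RR^E$ write $t(B) := \sum_{e \in B} t_e$. We
use two standard facts from the greedy algorithm~\cite{Oxley}. The bases that
minimize $t(B)$ are the bases of a matroid, and they depend only on the
relative order of the numbers $t_e$.

\subsection{Greedy bases}\label{sub:greedy}

We begin by choosing the side lengths of the box. The vector $x$ below is
Fujishige's lexicographically optimal base~\cite{Fujishige}.

\begin{lemma}\label{lem:dense}
    There are a matroid $M'$ on $E$ with bases $\Bases' \subseteq \Bases$ and a
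    vector $x \in \RR^E_{>0}$ such that
    \begin{enumerate}
        \item $x(E \setminus F) \ge r - \rk_{M'}(F)$ for all $F \subseteq E$,
            and
        \item $\prod_{e \in B} x_e \le \dfrac{r^r}{r!\,|\Bases|}$ for all $B
            \in \Bases'$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    The convex hull of the indicator vectors of the bases of $M$ contains a
    positive vector. Let $x$ maximize $\sum_e \log x_e$ on this polytope. Then
    $x$ also maximizes the linear function $y \mapsto \sum_e y_e/x_e$ on it.
    Let $\Bases'$ consist of the bases that maximize this function. They form a
    matroid $M'$, and $x$ is a convex combination of their indicator vectors.
    This implies~(1). The weights $-1/x_e$ and $\log x_e$ are in the same
    order, so the members of $\Bases'$ minimize $\prod_{e \in B} x_e$ over
    $\Bases$. Now~(2) follows from
    \[
        \sum_{B \in \Bases} \prod_{e \in B} x_e \ \le \ \frac{x(E)^r}{r!} \ = \
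        \frac{r^r}{r!} \, . \qedhere
    \]
\end{proof}

Fix $M'$ and $x$. Let $\mu$ be the uniform probability measure on the box $C :=
\prod_{e} [0,1/x_e]$, and put
\[
    W(t) \ := \ \min_{B \in \Bases'} t(B) \, .
\]
The next bound is a waiting-time argument of the kind used in matroid
sampling~\cite{Karger}.

\begin{lemma}\label{lem:tail}
    We have $\mu\{ t : W(t) \ge 3.3\,r \} \le 3^{-r}$.
\end{lemma}

\begin{proof}
    Let $T_e$ be independent exponential variables with rates $x_e$. The vector
    with coordinates $(1-e^{-x_eT_e})/x_e \le T_e$ has distribution $\mu$.
    Since $W$ is monotone, it suffices to bound $W(T)$. Let $e$ arrive at time
    $T_e$ and run the greedy algorithm in $M'$. When it has accepted $j$
    elements with closure $F$, no element outside $F$ has arrived. Given the
    past, the time $\delta_j$ until the next acceptance is therefore
    exponential with rate $x(E \setminus F) \ge r-j$. As $W(T) =
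    \sum_{j=0}^{r-1} (r-j)\,\delta_j$, the variable $W(T)$ is stochastically
    dominated by a sum of $r$ independent standard exponentials. Chernoff's
    bound gives $\Pr[W(T) \ge \alpha r] \le (\alpha e^{1-\alpha})^r$ for
    $\alpha > 1$, and $3.3\, e^{-2.3} < \frac13$.
\end{proof}

The map $\psi_j$ of Section~\ref{sub:counting} need not take values in $\|M\|$.
Instead we record by how much each element beats its best replacement:
\[
    g(t)_e \ := \ \min\Big( 1, \ \min_{B \in \Bases',\, e \notin B} t(B) - W(t)
    \Big) \, .
\]
Here an empty minimum is $+\infty$. The map $g : C \to \RR^E_{\ge0}$ is
continuous.

\begin{lemma}\label{lem:gap}
    The support of $g(t)$ is contained in every $B \in \Bases'$ with $t(B) =
    W(t)$. The set $g^{-1}(0)$ is contained in a finite union of linear
    subspaces of codimension $d+1$.
\end{lemma}

\begin{proof}
    We have $g(t)_e > 0$ if and only if $e$ lies in all lightest bases of $M'$.
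    This is the first claim. Suppose that $g(t) = 0$ and let $B$ be a lightest
    basis. Every $e \in B$ is avoided by another lightest basis. By basis
    exchange in the matroid of lightest bases, there is $e' \notin B$ with $t_e
    = t_{e'}$. These $r$ equations are linearly independent, because each $e
    \in B$ occurs in exactly one of them.
\end{proof}

\subsection{Counting bases}\label{sub:bases}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
    Define uniformly bounded continuous maps $F_j : C \to \RR^d$ by
    \[
        F_j(t) \ := \ \min(1, j\,\|g(t)\|_1) \cdot f\big( g(t)/\|g(t)\|_1 \big)
    \]
    if $g(t) \neq 0$, and $F_j(t) := 0$ otherwise. For small $\eps \le
    \frac1{60}$, let $\Cells$ and $z$ be given by
    Proposition~\ref{prop:partition}. We discard two kinds of cells.

    By Lemmas~\ref{lem:gap} and~\ref{lem:negligible}, the cells with $g(m(P)) =
    0$ have total measure $O(\eps)$. This is at most $\frac16$ if $\eps$ is
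    small enough.

    Next let $P$ be a cell with $W(m(P)) > 5r$. Lemma~\ref{lem:shrink} with
    $\lambda = \frac13$ gives a $3^{-d}$ fraction of $P$ on which
    \[
        W(t) \ \ge \ \tfrac23\, W(m(P)) - 2r\eps \ \ge \ 3.3\,r \, .
    \]
    By Lemma~\ref{lem:tail}, these cells have total measure at most $3^d \cdot
    3^{-r} = \frac13$.

    The remaining cells have total measure at least $\frac12$. Label each of
    them by a basis $B \in \Bases'$ that is lightest at its barycenter $m$.
    Since $g(m) \neq 0$, Proposition~\ref{prop:partition} and
    Lemma~\ref{lem:gap} give $z = f(g(m)/\|g(m)\|_1) \in f(\Delta_B)$. It
    remains to show that there are many labels.

    Let $Q$ be the union of the cells with label $B$ and put $\xi := \prod_{e
    \in B} x_e$. The function $t(B)$ is linear and at most $5r$ at the
    barycenters of these cells. So its mean over $Q$ is at most $5r$. On the
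    other hand, $\mu\{ t : t(B) \le s \} \le \xi s^r/r!$ for all $s \ge 0$.
    Define $s_0$ by $\mu(Q) = \xi s_0^r/r!$. Then the mean of $t(B)$ over $Q$
    is at least
    \[
        \int_0^{s_0} \big( 1 - (s/s_0)^r \big)\, ds \ = \ \frac{r}{r+1}\, s_0
        \, .
    \]
    Hence $s_0 \le 5(r+1)$. Using Lemma~\ref{lem:dense}(2), the inequality $r!
    \ge \sqrt{2\pi r}\,(r/e)^r$, and $5e^2 < 37$, we obtain
    \[
        \mu(Q) \ \le \ \frac{\xi\, 5^r (r+1)^r}{r!} \ \le \ \frac{e \cdot
        5^r}{|\Bases|} \Big( \frac{r^r}{r!} \Big)^2 \ \le \ \frac{e}{2\pi r}
        \cdot \frac{(5e^2)^r}{|\Bases|} \ \le \ \frac{37^r}{2\,|\Bases|} \, .
    \]
    Therefore at least $37^{-r}|\Bases|$ different labels occur.
\end{proof}

\section{Afterthoughts and questions}\label{sec:end}

\subsection{The constant for matroids}

We have not tried to optimize the number $37$. The proof of
Theorem~\ref{thm:sharp} does not carry over directly, since the $r$ smallest
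coordinates of a weight vector need not form a basis. We know of no matroid
that is worse than the uniform one.

\begin{question}
    Is $\depth(M,f) \ge \frac{(d+1)!}{(d+1)^{d+1}}\,|\Bases|$ for every matroid
    $M$ of rank $d+1$ and every continuous map $f$?
\end{question}

For $d \ge 3$ we cannot decide this even for partition matroids and linear
maps.

\subsection{A prescribed point}

In our theorems the point $z$ is chosen freely. Colorful simplicial depth is
also studied at the origin, assuming that every color class contains the origin
in its convex hull~\cite{DezaEtal}. This version of the question
in~\cite{LohoSanyal} is not answered here.

\begin{question}
    Suppose that $V : E \to \RR^d$ satisfies $0 \in \conv(V(D))$ for every
    cocircuit $D$ of $M$. What are the sharp bounds on the number of bases $B$
    with $0 \in \conv(V(B))$?
\end{question}

\subsection{Finding the point}

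The point $z$ comes from a zero of an equivariant map on a space of very large
dimension, so our proof gives no efficient way to locate it.

\begin{question}
    Given $n$ points in $\RR^d$, can a point that attains the bound of
    Theorem~\ref{thm:sharp} be computed in time polynomial in $n$ and $d$?
\end{question}

\end{document}
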